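\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathbf R}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[The vector Riesz transform]{The $L^p$ norm of the vector Riesz transform exceeds the Pichorides constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all $d\geq 2$ and $p\neq 2$, the vector Riesz transform on $\R^d$ has a strictly larger $L^p$ norm than the Hilbert transform. We also obtain new dimension-free upper bounds. They lie below Burkholder's constant for every $p\neq2$, and for $p>2$ they exceed the true norm by less than $1.1\%$. The upper bounds come from a determinant condition imposed on a pair of special functions.
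\end{abstract}

\maketitle

\section{Introduction}

Best constants for singular integrals are often borrowed from martingale theory. One finds a Bellman function for a suitable class of martingales, transfers the estimate to the operator, and checks that nothing was lost. For a single Riesz transform the right class is that of orthogonal, differentially subordinate martingales \cite{BW}. Ba\~nuelos and Os\k{e}kowski \cite{BO} recently found a dual form of this argument. It uses a convex function $B$ of two variables with $\det D^2B\geq b^2$, and it reaches the operator without probability. The present paper treats the full vector of Riesz transforms, which turns out to behave differently.

Let us fix the notation. Put $\Lambda=(-\Delta)^{1/2}$ on $\R^d$ and $\RR=(R_1,\ldots,R_d)=\nabla\Lambda^{-1}$. These operators will act on real-valued functions. For $1<p<\infty$ let $p'=p/(p-1)$ and $p^*=\max\{p,p'\}$. The following theorem is due to Pichorides \cite{Pic} for $d=1$ and to Iwaniec and Martin \cite{IM} in general. The upper bound is the conclusion of \cite[Theorem 4.1]{BO}.

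\begin{theorem}\label{old}
Each $R_j$ has norm $\cot(\pi/2p^*)$ on $L^p(\R^d)$.
\end{theorem}

Let $N_{p,d}$ be the least constant in the inequality
$$\Big\|\Big(\sum_{j=1}^d|R_jf|^2\Big)^{1/2}\Big\|_p\leq N_{p,d}\|f\|_p .$$
Clearly $N_{2,d}=1$. Stein \cite{St} proved that $N_{p,d}$ is bounded in $d$, and finding its value is a long-standing problem; see the survey \cite{Ba}. Theorem \ref{old} gives $N_{p,d}\geq\cot(\pi/2p^*)$. The classical upper bounds are $2(p^*-1)$, from \cite{BW}, and $\sqrt2\cot(\pi/2p)$ for $p\geq2$, from \cite{IM}. The method of rotations \cite{DR,Pis} gives $\sqrt{\pi/2}\,\|\xi\|_{p'}\cot(\pi/2p^*)$, where $\xi$ is a standard Gaussian variable. Moreover, $N_{p,d}/\cot(\pi/2p)\to1$ as $p\to\infty$ \cite{Ba}.

It is therefore natural to ask whether Theorem \ref{old} holds for the whole vector with the same constant. We show that it does not, although for $p>2$ it very nearly does. For $1<p<2$, let $z_p$ be the positive zero of the parabolic cylinder function $D_p$.

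\begin{theorem}\label{main}
Let $d\geq2$. If $p>2$, then
\begin{equation}\label{up1}
N_{p,d}\leq\gamma_p\cot\frac{\pi}{2p},\qquad\text{where}\quad \gamma_p^2=1+\frac{p(p-2)}{(p-1)^2(p+2)(p+4)}.
\end{equation}
If $1<p<2$, then
\begin{equation}\label{up2}
N_{p,d}\leq\frac{\gamma_p}{p-1},\qquad\text{where}\quad \gamma_p^2=\frac{1-\frac5{54}\,p(2-p)}{1-\frac18(p-1)(2-p)}<1.
\end{equation}
In the opposite direction, we have the strict inequalities
\begin{equation}\label{low}
N_{p,d}>\cot\frac{\pi}{2p}\quad(p>2),\qquad\qquad N_{p,d}>\frac1{z_p}>\tan\frac{\pi}{2p}\quad(1<p<2).
\end{equation}
\end{theorem}

Thus $N_{p,d}=\cot(\pi/2p^*)$ only in the known cases $d=1$ and $p=2$. For $p>2$ we have $\gamma_p<1.011$ and
$$0<N_{p,d}-\cot\frac\pi{2p}<\frac1{\pi p},$$
whereas the excess in the rotation bound does not tend to zero. For instance, $2.414<N_{4,d}<2.437$ for all $d\geq 2$. As $p\to1$, the limit points of $(p-1)N_{p,d}$ lie between $\sqrt{2/\pi}\approx0.798$ and $7/\sqrt{54}\approx0.953$; the Pichorides constant would give $2/\pi\approx0.637$. Finally, $N_{p,d}<p^*-1$ for every $p\neq2$. These consequences are checked in Remarks \ref{numbers} and \ref{zero}. We do not find the exact value of $N_{p,d}$, and the gap in \eqref{low} for $p>2$ is not quantified.

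The number $z_p$ enters martingale theory through the work of Davis \cite{Da}. Os\k{e}kowski \cite{Os} found the best constants for Hilbert-space-valued orthogonal martingales, which are $1/z_p$ for $1<p<2$ and $\cot(\pi/2p)$ for $p\geq3$. So \eqref{low} shows that $\RR$ does not even obey the vector-valued martingale bound. This contrasts with the Beurling--Ahlfors transform, whose norm has recently been shown to equal the martingale constant $p^*-1$ \cite{AAB}.

Several ingredients are taken from earlier work. The special function for \eqref{up1} is a stretched version of that of Pichorides. For \eqref{up2} we use the obstacle decomposition of Br\'ezis and Strauss in the form given in \cite{BHV}; it was first applied to $\RR$ by Ouyang, Spector and Stockdale \cite{OSS}, and it also underlies \cite{AAB}. We pass from a weak-type function to an $L^p$ function by integrating over dilations, as in \cite{BMS}. With Plancherel's identity alone, these two tools give the constant $1/(p-1)$. Our gain comes from a new quartic inequality. The lower bounds use an analogue of the quasiconvex envelope, built by superposing fast oscillations as in \cite{GMS}. For $p<2$ the envelope is tested on three plane waves, an idea of \v{S}ver\'ak \cite{Sv}.

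Section 2 presents the criterion behind both upper bounds. The estimates \eqref{up1} and \eqref{up2} are proved in Sections 3 and 4. Section 5, which can be read independently, is devoted to \eqref{low}.

\section{On the approach}

If $(u,v)$ is the Poisson extension of $(f,\RR f)$, a nontrivial Bellman function $U(u,|v|)$ cannot be expected to be superharmonic, since $\nabla u$ does not control $\nabla v$ pointwise. We compensate for this by subtracting a horizontal divergence, which involves a second function $\psi$.

\begin{proposition}\label{tool}
Let $p>2$ and $C>1$. Let $U(u,r)$ and $\psi(u,r)$ be functions on $\R\times[0,\infty)$, even in $u$, homogeneous of degrees $p$ and $p-2$, and smooth on $\mathcal D=\{r>0,\ r\neq C|u|\}$. Assume that $U(u,|v|)$ is of class $C^1$ on $\R\times\R^d$, and that its gradient and the map $\psi(u,|v|)v$ are locally Lipschitz. Put
$$A_1=-U_{uu}-\psi,\quad A_2=\psi+r\psi_r-U_{rr},\quad A_3=r\psi_u-2U_{ur},\quad A_4=r\psi_r .$$
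If on $\mathcal D$ we have
\begin{equation}\label{cond}
\psi\geq U_r/r,\qquad A_1\geq0,\qquad A_2\geq0,\qquad 4A_1A_2\geq A_3^2+A_4^2,
\end{equation}
then $\int_{\R^d}U(f,|\RR f|)\,dx\leq0$ for all $f\in L^p(\R^d)$.
\end{proposition}

\begin{proof}
By density we may assume that $f\neq0$ and $\widehat f\in C_0^\infty(\R^d\setminus\{0\})$. Consider the harmonic function $\phi=e^{-y\Lambda}\Lambda^{-1}f$, and put $u=\phi_y$, $v=\nabla_x\phi$, $r=|v|$. At $y=0$ we have $(u,v)=(-f,\RR f)$. The real-analytic functions $r^2$ and $r^2-C^2u^2$ do not vanish identically, because $\|v(\cdot,y)\|_2=\|u(\cdot,y)\|_2>0$. Hence $(u,r)\in\mathcal D$ almost everywhere. Below, $\nabla$ and $\Delta$ act in all $d+1$ variables.

\smallskip
\emph{Step 1. A pointwise inequality.} We have $u_y=-\dv_xv$, $v_y=\nabla_xu$ and $\Delta_xv=-\nabla_xu_y$. Therefore the field $Y=\frac12\nabla_x|v|^2+u_yv$ satisfies
$$\dv_xY=|\nabla_xv|^2-u_y^2=|\nabla v|^2-|\nabla u|^2.$$
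Fix a point with $(u,r)\in\mathcal D$, and rotate the $x$-axes so that $v=re_1$ there. Then $r_y=u_{x_1}$ at this point. With $J=u_yr_{x_1}-u_{x_1}r_y$, we get
$$Y\cdot\nabla_xu=r\,\nabla u\cdot\nabla r,\qquad Y\cdot\nabla_xr=r(|\nabla r|^2+J).$$
Since $v$ is harmonic, $r\Delta r=|\nabla v|^2-|\nabla r|^2\geq0$. The chain rule now gives
\begin{align*}
\dv_x\big(\psi(u,r)Y\big)-\Delta\big(U(u,r)\big)
={}&A_1|\nabla u|^2+A_2|\nabla r|^2+A_3\nabla u\cdot\nabla r+A_4J\\
&+(\psi-U_r/r)(|\nabla v|^2-|\nabla r|^2).
\end{align*}
By Lagrange's identity, $(\nabla u\cdot\nabla r)^2+J^2\leq|\nabla u|^2|\nabla r|^2$. So the terms with $A_3$ and $A_4$ contribute at least $-2\sqrt{A_1A_2}\,|\nabla u||\nabla r|$, and the whole expression is nonnegative.

\smallskip
\emph{Step 2. Integration.} The functions $\nabla(U(u,r))$ and $\psi(u,r)Y$ are locally Lipschitz. Together with their derivatives, they decay rapidly in $x$, locally uniformly in $y$. Hence $I(y)=\int U(u,r)\,dx$ has a locally Lipschitz derivative, and for almost all $y$,
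$$I''(y)=\int_{\R^d}\big[\Delta(U(u,r))-\dv_x(\psi(u,r) Y)\big]\,dx\leq0.$$
Thus $I$ is concave on $[0,\infty)$ and tends to $0$ at infinity. This forces $I(0)\leq0$.
\end{proof}

\begin{remark}
Suppose that $\psi=2U_r/r$ and $U_{rr}>0$. The partial Legendre transform $B(u,z)=\sup_r(rz-U(u,r))$ satisfies $\det D^2B=-U_{uu}/U_{rr}$, and the last condition in \eqref{cond} becomes
$$\det D^2B\geq1+(zB_{zz}/B_z)^2.$$
Without the last term, this is the condition of \cite[Proposition 2.1]{BO} with $b=1$.
\end{remark}

The following consequence will be needed in Section 4.

\begin{corollary}\label{quartic}
For $f\in L^4(\R^d)$ we have $\int f^2|\RR f|^2\geq\frac5{54}\int f^4$.
\end{corollary}

\begin{proof}
Take $U=\frac5{54}u^4-u^2r^2$ and $\psi=\frac32r^2-2u^2$. Then $\psi-U_r/r=\frac32r^2$ and
$$A_1=\tfrac89u^2+\tfrac12r^2,\qquad A_2=\tfrac92r^2,\qquad A_3=4ur,\qquad A_4=3r^2,$$
so $4A_1A_2=A_3^2+A_4^2$.
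\end{proof}

\section{Proof of \eqref{up1}}

Let $p>2$. Introduce the parameters
$$\theta_0=\frac\pi{2p},\qquad C=\gamma_p\cot\theta_0,\qquad k=\frac4{p+2},\qquad g=\frac{(1-k)^2}{1-2k/p}=\frac{p(p-2)}{(p+2)(p+4)},$$
so that $(p-1)^2(\gamma_p^2-1)=g$. For $0\leq t\leq\tan\theta_0$, put
$$\ell(t)=\Re(1+it)^{p-1},\qquad n(t)=\Re(1+it)^{p-2}.$$
Since $\Im(1+it)^{p-2}\geq0$, we have $n\geq\ell$, and $\ell$ decreases from $1$ to
$$\ell_0=\sin\theta_0\cos^{1-p}\theta_0\geq\tan\theta_0 .$$
Next, $n'(t)=-(p-2)\Im(1+it)^{p-3}$, so $n$ is nondecreasing if $p\leq3$ and decreasing if $p>3$. Finally, the derivative of $\cot\theta_0$ with respect to $p$ is $\frac2\pi(\theta_0/\sin\theta_0)^2\geq\frac2\pi$. Hence
\begin{equation}\label{cot}
\cot^2\theta_0\geq\big(1+\tfrac2\pi(p-2)\big)^2\geq\tfrac14(p-1)(p+2).
\end{equation}

\begin{lemma}\label{ell}
Let $D=\frac{p-2}{p+2}$ if $p\leq3$, and $D=\frac{8(p-2)}{3p(p+2)}$ if $p>3$. Then
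$$\ell_0\geq k-D\geq 2k/p+D/3.$$
\end{lemma}

\begin{proof}
The second inequality holds because $k-2k/p=\frac{4(p-2)}{p(p+2)}\geq\frac43D$. We turn to the first. If $p\leq3$, then $\ell'(0)=0$ and $\ell''\geq-(p-1)(p-2)$. By \eqref{cot},
$$1-\ell_0\leq\tfrac12(p-1)(p-2)\tan^2\theta_0\leq2D=1-k+D.$$
If $p>3$, then $\sin\theta_0\geq\frac3{2p}$ and $\cos^{1-p}\theta_0\geq1+\frac12(p-1)\theta_0^2\geq1+\frac{11}{9(p+2)}$. It follows that $p(k-\ell_0)\leq\frac{15p-29}{6(p+2)}\leq pD$.
\end{proof}

We will apply Proposition \ref{tool} to
$$U(u,r)=\begin{cases}\Re(r+i\gamma_pu)^p&\text{if }r\geq C|u|,\\ \ell_0(r^p-C^p|u|^p)&\text{if }r<C|u|,\end{cases}
\qquad\qquad\psi=\frac{2U_r}{r}-2kr^{p-2}.$$
In the first region, $\ell$ and $n$ will stand for their values at $t=\gamma_p|u|/r$. In the second region we set $\ell=n=\ell_0$. With this convention,
$$U_r=pr^{p-1}\ell,\qquad U_{rr}=p(p-1)r^{p-2}n,\qquad U_{uu}=-(1+\delta)U_{rr},$$
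where $\delta=\gamma_p^2-1$ in the first region and $\delta\geq C^2-1$ in the second.

\begin{proof}[Regularity and majorization]
On the rays $r=C|u|$ both formulas vanish and give the same value of $U_r$. Hence their gradients agree there, and $\psi$ is continuous. Since $p>2$, the regularity assumptions of Proposition \ref{tool} follow by homogeneity. Furthermore, $\partial_r(U-\ell_0r^p)=pr^{p-1}(\ell-\ell_0)\geq0$, so
\begin{equation}\label{maj}
U(u,r)\geq\ell_0(r^p-C^p|u|^p)\qquad\text{everywhere.}\qedhere
\end{equation}
\end{proof}

\begin{proof}[The condition \eqref{cond}]
By Lemma \ref{ell} we have $n\geq\ell>2k/p$. This gives $\psi\geq U_r/r$ and
$$A_2=p(p-1)r^{p-2}(n-2k/p)>0.$$
With $E=2pr^{p-2}(\ell-k)$, we compute that $A_1=\delta U_{rr}+A_2-E$, $A_3=0$ and $A_4=2A_2-E$. Thus $4A_1A_2-A_4^2=4\delta U_{rr}A_2-E^2$, and it suffices to prove
\begin{equation}\label{key}
(\ell-k)^2\leq(p-1)^2\delta\,n\,(n-2k/p).
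\end{equation}
Indeed, $A_1\geq0$ is then automatic. Note that $(p-1)^2\delta\geq g$ in both regions.

\smallskip
\emph{The case $\ell\geq k$.} The function $s\mapsto\frac{s-k}{s}\cdot\frac{s-k}{s-2k/p}$ increases on $[k,1]$ and equals $g$ at $s=1$. So $(\ell-k)^2\leq g\,\ell(\ell-2k/p)$, and \eqref{key} follows from $n\geq\ell$.

\smallskip
\emph{The case $\ell<k$, $r>C|u|$.} The left side of \eqref{key} is at most $D^2$. If $p\leq3$, then $n\geq1$, and the right side is at least $g(1-2k/p)=D^2$. If $p>3$, then $n\geq n(\tan\theta_0)=2\sin\theta_0\cos^{3-p}\theta_0\geq3/p$. The inequality $D^2\leq g\cdot\frac3p\cdot\frac{3-2k}p$ is equivalent to $17p^2-182p+512\geq0$, and this quadratic has negative discriminant.

\smallskip
\emph{The case $\ell<k$, $r<C|u|$.} The left side is again at most $D^2$. By \eqref{cot}, $\delta\geq\frac14(p-2)(p+2)\geq\frac14(p+2)^2D$. Also $n\geq\frac\pi{2p}$ and $n-2k/p\geq D/3$. Hence the right side is at least $\pi(p-1)^2(p+2)^2D^2/(24p)\geq D^2$.
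\end{proof}

Proposition \ref{tool} and \eqref{maj} give $\|\RR f\|_p\leq C\|f\|_p$, which is \eqref{up1}.

\begin{remark}\label{numbers}
With $s=p-2$, the bound $\gamma_p^2\leq1+\frac1{46}$ is equivalent to
$$(s-1)^2(s^2+14s+26)+4s-2\geq0.$$
This is clear for $s\leq\frac12$ and for $s\geq\frac12$, so $\gamma_p<1.011$. Next, $\gamma_p^2<1+p^{-2}$ and $\cot\theta_0<2p/\pi$ give $C-\cot\theta_0<1/(\pi p)$. Finally, $\cot\theta_0\leq1+\frac\pi4s$ and $\gamma_p\leq1+\frac{s}{24(p-1)}$ give $C\leq1+(\frac\pi4+\frac1{24})s<p-1$.
\end{remark}

\section{Proof of \eqref{up2}}

We need \cite[Theorem 2.1]{BHV} for the Poisson semigroup, at height $1$.

\begin{lemma}[\cite{BHV}]\label{dec}
Let $f\in L^1\cap L^2$ and $\delta>0$. There are $w,\phi\in W^{1,2}(\R^d)$ and $G,g\in L^1\cap L^2$ such that
\begin{gather*}
|f|=(\Lambda+\delta)w+G,\qquad f=(\Lambda+\delta)\phi+g,\\
|\phi|\leq w,\qquad|g|\leq G\leq1,\qquad\|G\|_1\leq\|f\|_1.
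\end{gather*}
Moreover, $G=1$ a.e. on $\{w>0\}$ and $\Lambda w\leq0$ a.e. on $\{w=0\}$.
\end{lemma}

Taking real parts, we may assume that $\phi$ and $g$ are real. Let $1<p<2$, and put $c=\frac5{54}$, $C=\gamma_p/(p-1)$ and $\theta=(p-1)/p$. For $u,r\geq0$ define
$$V(u,r)=r^2-u^2+cu^4-u^2r^2,\qquad\Pi(u)=c-1+\kappa(1-u),$$
where $\kappa$ is chosen so that $\Pi(\theta)=V(\theta,C\theta)$. For $u\in[0,1]$, the function $V$ is concave and nonincreasing in $u$, and nondecreasing in $r$. In addition, $V(1,r)=\Pi(1)$ for all $r$. The concave function $V(\cdot,C\theta)-\Pi$ vanishes at $\theta$ and at $1$. Hence it is nonpositive on $[0,\theta]$ and nonnegative on $[\theta,1]$. In particular $\Pi(0)\geq C^2\theta^2>0$, and so $\kappa>0$.

The special function of this section is
$$U(u,r)=\int_0^\infty t^{p-1}L\Big(\frac ut,\frac rt\Big)dt,\qquad
L(u,r)=\begin{cases}\min\{V(u,r),\Pi(u)\}&\text{if }u\leq1,\\ \Pi(u)&\text{if }u>1.\end{cases}$$
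The function $L$ is continuous. For some constant $K$ it satisfies $L\geq-Ku$ and $|L|\leq K\min\{u^2+r^2,1+u\}$. So the integral converges absolutely, and it is $O(u^p+r^p)$ even with $|L|$ in place of $L$.

\begin{proof}[The integral inequality]
Let $f\in L^1\cap L^2$ and apply Lemma \ref{dec}. Put $F_\delta=\RR g+\nabla\phi=\RR f-\delta\RR\phi$. We claim that almost everywhere
\begin{equation}\label{ptw}
L(|f|,|F_\delta|)\leq V(|g|,|\RR g|)+\kappa(G-|f|).
\end{equation}
On $\{w>0\}$ we have $G=1$, so the right side is at least $c-1+\kappa(1-|f|)=\Pi(|f|)$. On $\{w=0\}$ we have $\phi=0$, hence $\nabla\phi=0$ and $F_\delta=\RR g$. There we also have $|f|\leq G\leq1$. The right side is at least $V(G,|\RR g|)+\kappa(G-|f|)$, which is concave in $G\in[|f|,1]$. Its values at the two endpoints are $V(|f|,|\RR g|)$ and $\Pi(|f|)$. This proves \eqref{ptw}.

By Plancherel's identity and Corollary \ref{quartic}, $\int V(|g|,|\RR g|)\leq0$. Since $\|G\|_1\leq\|f\|_1$, we obtain $\int L(|f|,|F_\delta|)\leq0$. Now $\delta\phi=\delta(\Lambda+\delta)^{-1}(f-g)$, and $f-g$ is bounded in $L^1\cap L^2$ uniformly in $\delta$. Splitting the frequencies at $|\xi|=\sqrt\delta$, we see that $\|\delta\phi\|_2\to0$ as $\delta\to0$. So $F_\delta\to\RR f$ almost everywhere along a sequence, and Fatou's lemma gives $\int L(|f|,|\RR f|)\leq0$. Applying this to $f/t$ and integrating against $t^{p-1}dt$, we get
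\begin{equation}\label{intU}
\int_{\R^d}U(|f|,|\RR f|)\,dx\leq0.\qedhere
\end{equation}
\end{proof}

\begin{proof}[The majorization]
We first show that $U(\theta,C\theta)\geq0$. By the sign of $V(\cdot,C\theta)-\Pi$ and the monotonicity of $V$ in $r$, the value $L(\theta/t,C\theta/t)$ is given by $\Pi$ for $t<1$ and by $V$ for $t>1$. Since $\int_0^1t^{p-1}(1-\theta/t)\,dt=0$,
$$U(\theta,C\theta)=-\frac{1-c}p+\frac{(C^2-1)\theta^2}{2-p}-\frac{(C^2-c)\theta^4}{4-p}.$$
Put $\beta=(2-p)\theta^2/(4-p)$, and note that $\beta\leq\frac18(p-1)(2-p)$. By the definition of $\gamma_p$,
$$p^2(2-p)U(\theta,C\theta)=\gamma_p^2(1-\beta)-1+cp(2-p)+c\beta(p-1)^2\geq0.$$

Next, let $S=\{(u,r):u<1,\ V(u,r)<\Pi(u)\}$. We have $L_r=2r(1-u^2)1_S$ almost everywhere. A change of variables gives
$$\frac{U_r(u,r)}{r^{p-1}}=2\int_0^\infty s^{1-p}\Big(1-\frac{s^2u^2}{r^2}\Big)1_S\Big(\frac{su}r,s\Big)ds>0.$$
The function $V(\cdot,s)-\Pi$ is concave and vanishes at $1$. Hence $1_S$ is nonincreasing in its first variable, and the integral is nondecreasing in $r$. In other words, $U(u,\cdot)$ is a convex increasing function of $r^p$. It lies above its tangent at $r=Cu$, so by homogeneity there is $A>0$ such that
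$$U(u,r)\geq U(u,Cu)+A(r^p-C^pu^p)\geq A(r^p-C^pu^p).\qedhere$$
\end{proof}

Together with \eqref{intU}, this proves \eqref{up2}.

\section{Proof of \eqref{low}}

Fix $d\geq2$ and write $N=N_{p,d}$. Let $\mathcal T$ be the class of real trigonometric polynomials on $\R^d$ with arbitrary nonzero frequencies, and let $\M$ denote the mean value over $\R^d$. Put
$$Tf=(f,\RR f),\qquad V(u,v)=|v|^p-N^p|u|^p\quad\text{for }(u,v)\in\R\times\R^d.$$
Then $\M V(Tf)\leq0$ for $f\in\mathcal T$. This is de Leeuw's transference: apply the inequality defining $N$ to $f(x)\varphi(x/n)$, where $\widehat\varphi\in C_0^\infty$, and let $n\to\infty$. Define
$$W(z)=\sup_{g\in\mathcal T}\M V(z+Tg),\qquad z\in\R\times\R^d.$$
Then $W\geq V$ and $W(0)=0$. Also, $W$ is homogeneous of degree $p$. Replacing $g$ by $-g$ or by $g\circ O$, with $O$ orthogonal, we see that $W(u,v)$ depends only on $|u|$ and $|v|$.

\begin{lemma}\label{env}
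For every smooth periodic $f$ with $\M f=0$ and every $z$,
\begin{equation}\label{qc}
\M W(z+Tf)\leq W(z).
\end{equation}
The even function $\Omega(\theta)=W(\sin\theta,e_1\cos\theta)$ is finite, Lipschitz and semiconcave, and $\Omega''+p^2\Omega\leq0$ in the sense of distributions.
\end{lemma}

\begin{proof}
The functions $V_g(z)=\M V(z+Tg)$ are continuous. So $W$ is lower semicontinuous, and $W=\sup_jV_{g_j}$ for some sequence $(g_j)$ in $\mathcal T$. Suppose first that $f\in\mathcal T$ is periodic, and fix $m$. Divide the period cell into Borel sets $E_1,\ldots,E_m$ so that on $E_j$ the number $V_{g_j}(z+Tf)$ is the largest of the first $m$. Let $\chi_1,\ldots,\chi_m$ be real trigonometric polynomials with the periods of $f$. For large $n$, the function $f_n=f+\sum_j\chi_j(x)g_j(nx)$ belongs to $\mathcal T$. Since the symbol of $\RR$ is homogeneous of degree zero,
$$Tf_n=Tf+\sum_j\chi_j(x)(Tg_j)(nx)+o(1)\qquad\text{uniformly.}$$
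Therefore
$$W(z)\geq\lim_{n\to\infty}\M V(z+Tf_n)=\M_x\M_{x'}V\Big(z+Tf(x)+\sum_j\chi_j(x)Tg_j(x')\Big).$$
The last equality is clear for a polynomial in place of $V$, and it follows for $V$ by uniform approximation on bounded sets. Letting $\chi_j\to1_{E_j}$ in $L^p$, we get $W(z)\geq\M\max_{j\leq m}V_{g_j}(z+Tf)$. Now let $m\to\infty$. For smooth periodic $f$, approximate by Fourier sums and use Fatou's lemma. This proves \eqref{qc}.

With $f=t\cos x_1$, \eqref{qc} says that $(u,s)\mapsto W(u,se_1)$ is superharmonic in the plane; it is not identically infinite, as $W(0)=0$. Hence $\Omega$ is integrable and $\Omega''\leq-p^2\Omega\leq p^2N^p$. So $\Omega$ agrees almost everywhere with a Lipschitz semiconcave function. The agreement holds everywhere, since a superharmonic function is the limit of its averages over small discs.
\end{proof}

In each range of $p$ we will see that equality in \eqref{low} determines $W$ on a cone. We then exhibit a function $f$ which violates \eqref{qc}.

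\begin{proof}[The case $1<p<2$]
\emph{Step 1. Davis's function.} For $u\geq0$ and $r\in\R$, put
$$H(u,r)=\frac1{\Gamma(-p)}\int_0^\infty\big(e^{-ut-r^2t^2/2}-1+ut\big)t^{-p-1}dt,\qquad h(x)=H(x,1).$$
Here $\Gamma(-p)>0$. The function $H$ is homogeneous of degree $p$ and smooth for $u>0$. Differentiating under the integral, we find that $H_{uu}+H_r/r=0$ and $\Delta H>0$ for $r\neq0$, and that
\begin{equation}\label{expH}
H(u,r)=u^p-\tfrac12p(p-1)u^{p-2}r^2+O(r^4)\qquad\text{near }(1,0).
\end{equation}
Thus $h''-xh'+ph=0$ and $h(x)\sim x^p$ at infinity, which means that $h=e^{x^2/4}D_p$. We have $h(0)<0$ and $h'>0$, so $h$ has exactly one positive zero $z_p$.

Let $\Theta(\theta)=H(\cos\theta,\sin\theta)$ and $\tan\theta_1=1/z_p$. Then $\Theta''+p^2\Theta>0$ on $(0,\theta_1)$, while $\Theta'(0)=\Theta(\theta_1)=0$ and $\Theta'(\theta_1)<0$. If $\theta_1\leq\pi/2p$, we would get
$$0<\int_0^{\theta_1}(\Theta''+p^2\Theta)\cos p\theta\,d\theta=\Theta'(\theta_1)\cos p\theta_1\leq0.$$
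Hence $1/z_p>\tan(\pi/2p)$.

\smallskip
\emph{Step 2. Identification of $W$.} Put $\widetilde W(u,\tau)=W(u,\sqrt\tau e_1)$. With $f=t\cos x_2$, \eqref{qc} gives
$$\frac1{2\pi}\int_0^{2\pi}\widetilde W(u+t\cos s,\tau+t^2\sin^2s)\,ds\leq\widetilde W(u,\tau).$$
Letting $t\to0$, we obtain $\widetilde W_{uu}+2\widetilde W_\tau\leq0$ in the sense of distributions on $\{\tau>0\}$. So for $\omega(x)=W(x,e_1)$, the distribution $\nu=-(\omega''-x\omega'+p\omega)$ is a nonnegative measure. By Lemma \ref{env}, $\omega$ and $\omega'$ grow at most polynomially. Integration by parts yields
$$\int_{(z_p,\infty)}h(x)e^{-x^2/2}d\nu(x)=-\omega(z_p)h'(z_p)e^{-z_p^2/2}.$$
Hence $0\geq\omega(z_p)\geq1-N^pz_p^p$, that is, $N\geq1/z_p$.

Suppose that $N=1/z_p$. Then $\omega(z_p)=0$ and $\nu$ vanishes on $(z_p,\infty)$, so $\omega=-\kappa h$ there, for some constant $\kappa$. The function $\omega$ touches $1-(x/z_p)^p$ from above at $z_p$. By semiconcavity, $\omega'(z_p+)\leq\omega'(z_p-)\leq-p/z_p$, so $\kappa>0$. We conclude that $W(u,v)=-\kappa H(u,|v|)$ near $(1,0)$.

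\smallskip
\emph{Step 3. Three waves.} Let $f=\cos x_1+\cos x_2+\cos(x_1+x_2)$. Then
$$|\RR f|^2=\sin^2x_1+\sin^2x_2+\sin^2(x_1+x_2)+\sqrt2\sin(x_1+x_2)(\sin x_1+\sin x_2).$$
This gives $\M|\RR f|^2=\M f^2$ and $\M(f|\RR f|^2)=\frac{\sqrt2}2$, while $\M f^3=\frac32$. By \eqref{expH},
$$\M H(1+\e f,|\e\RR f|)=1+\tfrac14p(p-1)(p-2)(1-\sqrt2)\e^3+O(\e^4).$$
This is less than $1$ for small $\e<0$, which contradicts \eqref{qc} at $z=(1,0)$.
\end{proof}

\begin{remark}\label{zero}
The classical formulas $D_p(0)=2^{p/2}\sqrt\pi/\Gamma(\frac{1-p}2)$ and $D_1(x)=xe^{-x^2/4}$ give $z_p\sim\sqrt{\pi/2}\,(p-1)$ as $p\to1$.
\end{remark}

\begin{proof}[The case $p>2$]
\emph{Step 1. Identification of $W$.} Let $\theta_0=\pi/2p$, and suppose that $N\leq\cot\theta_0$. Then $\Omega(\theta_0)\geq\cos^p\theta_0-N^p\sin^p\theta_0\geq0$. The measure $\nu=-(\Omega''+p^2\Omega)$ is nonnegative, and
$$\int_{(-\theta_0,\theta_0)}\cos p\theta\,d\nu(\theta)=-2p\,\Omega(\theta_0)\leq0.$$
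So $\nu$ vanishes on this interval, and $\Omega(\theta)=\Omega(0)\cos p\theta$ there, with $\Omega(0)\geq1$. Thus on the cone $\mathcal C=\{|u|<|v|\tan\theta_0\}$, the function $W$ is a positive multiple of
$$U(u,v)=\Re(|v|+iu)^p.$$

\emph{Step 2. The second variation.} Let $F$ and $\Xi$ be bounded holomorphic functions of $\zeta=x+iy$ in a half-plane $y>-y_0$, where $y_0>0$. Assume that they have a common real period and that $\Xi(i\infty)=0$. Assume also that for $y\geq0$ the values of $F$ stay in a compact subset of the open sector $|\arg F|<\theta_0$. Put
$$G=p(p-1)F^{p-2},\qquad\lambda=\frac{p\Re F^{p-1}}{\Re F}>0,\qquad\eta=\Re\Xi|_{y=0}.$$
We claim that, with the means taken in $x$,
\begin{equation}\label{second}
\M(\lambda\eta^2)\leq2\int_0^\infty y\,\M\big(|\Xi'|^2\Re G\big)\,dy.
\end{equation}

Let $f_0=\Im(F(x_1)-F(i\infty))$ and $z=(\Im F(i\infty),e_1\Re F(i\infty))$. Then $z+Tf_0=(\Im F,e_1\Re F)$ ranges in a compact subset of $\mathcal C$. Since $F^p$ is holomorphic, $\M U(z+Tf_0)=U(z)$. For $k>0$ let $\Lambda_k=(k^2-\partial_x^2)^{1/2}$, and put $f_1=(\Lambda_k\eta)(x_1)\cos kx_2$. Then
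$$\RR f_1=\big(\eta'(x_1)\cos kx_2,\ -k\eta(x_1)\sin kx_2,\ 0,\ldots,0\big).$$
By \eqref{qc} and Step 1, the function $t\mapsto\M U(z+Tf_0+tTf_1)$ has a local maximum at $0$. Its second derivative there is nonpositive, which means that
$$\Re\M\big(G(\eta'+i\Lambda_k\eta)^2\big)+k^2\M(\lambda\eta^2)\leq0.$$
As $k\to0$, we have $\eta'+i\Lambda_k\eta=\Xi'+\frac i2k^2\Lambda^{-1}\eta+O(k^4)$ uniformly. Moreover, $\M(G\,\Xi'^2)=0$. Dividing by $k^2$, we obtain in the limit
$$\M(\lambda\eta^2)\leq\Im\M(G\,\Xi'\Lambda^{-1}\eta).$$
Write $G\,\Xi'=\sum_{\xi>0}a_\xi e^{i\xi\zeta}$ and $\Xi=\sum_{\xi>0}b_\xi e^{i\xi\zeta}$. The right sides of the last inequality and of \eqref{second} both equal $\frac12\Im\sum a_\xi\overline{b_\xi}/\xi$. This proves the claim.

\smallskip
\emph{Step 3. The test functions.} Let $a=1/p$, $\e>0$ and $b=a+\e$. Put $Z=1-i\zeta$ and $Z_m=m(1-e^{-Z/m})$ for $m\geq1$. For $y\geq0$, the function $Z_m$ is bounded and $\Re Z_m\geq m(1-e^{-1/m})$. So \eqref{second} applies to $F=Z_m^{-a}$ and $\Xi=Z_m^{-b}-m^{-b}$, with period $2\pi m$.

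Multiply \eqref{second} by $2\pi m$ and let $m\to\infty$. For $|x|\leq\pi m$ we have $|Z_m|\gtrsim\min\{|Z|,m\}$. Hence, uniformly in $m$,
$$y|G||\Xi'|^2\lesssim y|Z_m|^{-3-2\e}e^{-2(1+y)/m}\lesssim y|Z|^{-3-2\e},$$
and the last function is integrable over the upper half-plane. We use dominated convergence on the right and Fatou's lemma on the left. The result is that for $F=Z^{-a}$ and $\Xi=Z^{-b}$,
\begin{equation}\label{limit}
I_1:=\int_\R\lambda\eta^2\,dx\ \leq\ I_2:=2\int_0^\infty\!\!\int_\R y|\Xi'|^2\Re G\,dx\,dy.
\end{equation}

\emph{Step 4. Evaluation.} We use Cauchy's integral \cite[(5.12.5)]{DLMF}: for $s>0$,
$$Q(s,t):=\int_{-\pi/2}^{\pi/2}\cos^{s-1}\phi\,\cos t\phi\,d\phi=\frac{\pi2^{1-s}\Gamma(s)}{\Gamma(\frac{s+1+t}2)\Gamma(\frac{s+1-t}2)}.$$
Write $Z=\rho e^{i\phi}$, so that $y=\rho\cos\phi-1$. We have
$$|\Xi'|^2\Re G=p(p-1)b^2\rho^{-3-2\e}\cos((1-2a)\phi).$$
Integrating first over $\rho>1/\cos\phi$, we get
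$$I_2=\frac{p(p-1)b^2}{\e(1+2\e)}\,Q(2+2\e,1-2a)=\frac{\pi p\,2^{-2\e}\Gamma(2\e)\,(p-1)b^2}{\Gamma(2-a+\e)\Gamma(1+a+\e)}.$$
On the boundary, $\rho=1/\cos\phi$ and $|dx|=d\phi/\cos^2\phi$. Therefore
$$I_1=p\int_{-\pi/2}^{\pi/2}\cos^{2\e-1}\phi\ \cos((1-a)\phi)\,\frac{\cos^2b\phi}{\cos a\phi}\,d\phi.$$
Now $\cos^2b\phi=\cos a\phi\,\cos((a+2\e)\phi)+\sin^2\e\phi$, and $Q(2\e,1+2\e)=0$. Hence
$$I_1\geq\frac p2\big[Q(2\e,1+2\e)+Q(2\e,1-2a-2\e)\big]=\frac{\pi p\,2^{-2\e}\Gamma(2\e)}{\Gamma(1-a)\Gamma(a+2\e)}.$$
Thus \eqref{limit} implies that for all $\e>0$,
$$q(\e):=\frac{(p-1)(a+\e)^2\,\Gamma(1-a)\Gamma(a+2\e)}{\Gamma(2-a+\e)\Gamma(1+a+\e)}\geq1.$$
However, $q(0)=(p-1)a/(1-a)=1$ and
$$q'(0)=\frac{\Gamma'}{\Gamma}(1+a)-\frac{\Gamma'}{\Gamma}(2-a)<0,$$
because $a<\frac12$ and $\log\Gamma$ is strictly convex. This contradiction shows that $N>\cot\theta_0$, and the proof of Theorem \ref{main} is complete.
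\end{proof}

\end{document}
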